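\documentclass[a4paper,11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ep}{\varepsilon}
\newcommand{\en}[1]{\left\langle #1\right\rangle}
\newcommand{\dt}{\,\mathrm{d}t}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\per}{\mathrm{per}}
\DeclareMathOperator{\diam}{diam}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}

\newtheorem*{definition*}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem*{example}{Example}
\allowdisplaybreaks

\title{Long-time tails and corrector estimates for non-gradient lattice gases}
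\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider exclusion processes on $\Z^d$, $d\ge1$, with positive local jump rates that are reversible for the Bernoulli measures. Neither a gradient condition nor smallness is assumed. We bound the autocorrelation of the total current by $t^{-(d+3)+\ep}$ if the rates are invariant under $x\mapsto-x$, and by $t^{-(d/2+2)+\ep}$ in general. Local and periodic approximations of the diffusion matrix at scale $R$ converge at the rates $R^{-(2d+4)+\ep}$ and $R^{-(d+2)+\ep}$ in these two cases. For the autocorrelation and the local approximation, the exponents are optimal for almost all rates of sufficiently large range (assuming $d\ge2$ in the second case). The proof treats the generator as an elliptic system with infinitely many components and uses neither Green functions nor a maximum principle.
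\end{abstract}

\section{Introduction}

The subject of this paper is the transport of particles in the lattice gas with generator
\begin{equation}\label{gen}
Lf(\eta)=\sum_b c_b(\eta)\nabla_bf(\eta),\qquad \nabla_bf(\eta):=f(\eta^b)-f(\eta),\qquad \eta\in\{0,1\}^{\Z^d}.
\end{equation}
The sum runs over nearest-neighbour bonds, and $\eta^b$ is obtained by exchanging the occupation numbers at the two ends of $b$. The rate $c_b$ depends on the sites around $b$ but not on $b$ itself, so the Bernoulli measure $\en{\cdot}$ of any density $\rho\in(0,1)$ is reversible.

On large scales the density solves $\partial_t\rho=\nabla\cdot D(\rho)\nabla\rho$. This was proved by Funaki, Uchiyama and Yau \cite{FUY} with the non-gradient method of Varadhan \cite{V} and Quastel \cite{Q}. As in homogenization, the matrix $D$ is determined by a corrector problem. With $\chi=\rho(1-\rho)$ and $b_i=\{0,e_i\}$,
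\begin{equation}\label{var}
p\cdot Dp=\frac1{2\chi}\inf_f\sum_{i=1}^d\Big\langle c_{b_i}\Big(p_i(\eta_0-\eta_{e_i})+\sum_{z\in\Z^d}\nabla_{b_i}\tau_zf\Big)^2\Big\rangle,
\end{equation}
where $f$ ranges over local functions. An equivalent expression is the Green--Kubo formula
\begin{equation}\label{GK}
p\cdot Dp=\sum_{i=1}^dp_i^2\en{c_{b_i}}-\frac1\chi\int_0^\infty K(t)\dt,
\end{equation}
where $K$ is the autocorrelation of the total current in direction $p$ (see Spohn \cite{Sp}). For the special class of gradient models $K$ vanishes. For all other models two questions arise. How fast does $K(t)$ decay? How large is the error in \eqref{var} if $f$ may only depend on a box of size $R$?

For a random walk among independent, uniformly elliptic conductances the corresponding questions are well understood, through the work of Gloria and Otto \cite{GO} and of Gloria, Neukamm and Otto \cite{GNO}. Those arguments freeze the environment and estimate the Green function of the walk. In a lattice gas the environment consists of the moving particles themselves, and much less is known. Giunti, Gu and Mourrat \cite{GGM} obtained an algebraic rate for finite-volume approximations of $D$ in a continuum model. Funaki, Gu and Wang \cite{FGW} proved the bound $R^{-\alpha}$ for the error in \eqref{var}, with a function $f$ that serves all densities at once. Both papers adapt the subadditive method of Armstrong and Smart \cite{AS}, which yields a small unspecified exponent $\alpha>0$. These estimates have since been applied to the relaxation of local observables \cite{GY} and to additive functionals \cite{GYZ}. To our knowledge the correct exponent has remained open for both questions, in every dimension.

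We determine these exponents. Their values can be guessed from the theory of long-time tails, which goes back to the simulations of Alder and Wainwright \cite{AW}. A product of $k$ density fluctuations carrying $m$ derivatives should contribute $t^{-(k-1)d/2-m}$ to $K$. Terms with $m=0$ are absent because the current has mean zero at every density. Terms with $k=1$ or $m=1$ are total derivatives, and drop out of the total current. The slowest remaining term is $(k,m)=(2,2)$, which gives $t^{-(d/2+2)}$. If the rates are invariant under $x\mapsto-x$, then $m$ must be odd, and the slowest term is $(k,m)=(3,3)$, which gives $t^{-(d+3)}$. Power counting of this kind is familiar in physics (see, e.g., \cite{MOH,De}). Our contribution is the proof.

The method comes from the Green function-free argument of Bella and Otto \cite[Theorem 2]{BO} for elliptic systems with random coefficients. They use Caccioppoli's inequality to control a solution in a ball by finitely many linear functionals, plus a small multiple of its norm in a larger ball. The second term is then absorbed, so that only the functionals have to be estimated. Since no maximum principle is involved, the scheme is suited to \eqref{gen}, which becomes an elliptic system with infinitely many components when expanded in products of occupation variables. This expansion is the generalized duality used by Landim, Olla and Varadhan \cite{LOV} and by Bernardin \cite{Be}.

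Two further ingredients are needed. The first is a Caccioppoli inequality on configuration space. A version with an additional energy term on the right-hand side appears in \cite{GGM}, and we avoid that term by a different choice of cut-off. The second is a way to estimate the finitely many surviving components. For this we use two-scale convergence \cite{Al} and the compactness iteration of Avellaneda and Lin \cite{AL}. As the whole argument works for systems, it also covers complex rates, and this is how we prove optimality.

Section \ref{sec:res} contains the results. The main ingredients are stated in Section \ref{sec:ing} and proved in Section \ref{sec:pf}. The upper bounds follow in Section \ref{sec:up} and their optimality in Section \ref{sec:low}. Section \ref{sec:closed} supplies the proof of a known lemma on closed forms.

\medskip
{\bf Notation.} On $\Z^d$ we use the supremum norm, and $\Lambda_R=\{x\in\Z^d:|x|\le R\}$. Shifts act by $\tau_zf(\eta)=f(\eta(\cdot+z))$. We write $\#S$ for the cardinality of $S$. The direction $p\in\R^d$ in the theorems is a unit vector.

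\section{Setting and the main results}\label{sec:res}

\begin{definition*}[\sc Rates]
Fix an integer $r\ge1$, and let $N_b$ be the set of sites outside the bond $b$ within distance $r$ of it. Rates of range $r$ are positive functions $c_b$ of $\eta|_{N_b}$ such that $c_{b+z}=\tau_zc_b$. They are \emph{even} if $c_{-b}(\eta(-\cdot))=c_b(\eta)$. We choose $\lambda\in(0,1)$ with $\lambda\le c_b\le\lambda^{-1}$, and we set
\[
\beta:=d+3\quad\text{in the even case},\qquad\beta:=\frac d2+2\quad\text{in the general case}.
\]
\end{definition*}

\begin{definition*}[\sc Current autocorrelation]
Let $\eta(t)$ be the process started from $\en{\cdot}$. We put
\[
j:=\sum_{i=1}^dp_i\,c_{b_i}(\eta_0-\eta_{e_i}),\qquad K(t):=\sum_{z\in\Z^d}\mathbb E\big[j(\eta(t))\,\tau_zj(\eta(0))\big].
\]
\end{definition*}

\begin{definition*}[\sc Approximations of $D$]
For an integer $R\ge1$, define $D_R$ by restricting \eqref{var} to functions of $\eta|_{\Lambda_R}$. On the torus $\mathbb T_M=(\Z/M\Z)^d$, $M\ge100r$, with the Bernoulli measure, define
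\[
p\cdot D^\per_Mp:=\frac1{2\chi M^d}\min_F\sum_{z\in\mathbb T_M}\sum_{i=1}^d\en{c_{b_i+z}\big(p_i(\eta_z-\eta_{z+e_i})+\nabla_{b_i+z}F\big)^2}.
\]
\end{definition*}

\begin{theorem}\label{thm1}
For every $\ep>0$ and $t\ge0$,
\[
0\le K(t)\le C(d,r,\lambda,\ep)\,\chi\,(1+t)^{-\beta+\ep}.
\]
\end{theorem}

\begin{theorem}\label{thm2}
For every $\ep>0$, with $C=C(d,r,\lambda,\ep)$,
\[
0\le p\cdot(D_R-D)p\le CR^{-2(\beta-1)+\ep},\qquad|p\cdot(D_M^\per-D)p|\le CM^{-2(\beta-1)+\ep}.
\]
\end{theorem}

The constants do not depend on the density. The rates of range $r$ form an open cone in a finite-dimensional vector space, and so do the even ones. The next theorem refers to Lebesgue measure on these spaces.

\begin{theorem}\label{thm3}
Fix $\rho$ and $p$, and let $r\ge r_*(d)$. For almost all even rates of range $r$,
\[
\limsup_{t\to\infty}\frac{\log K(t)}{\log t}=-\beta,\qquad\limsup_{R\to\infty}\frac{\log\big(p\cdot(D_R-D)p\big)}{\log R}=-2(\beta-1)
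\]
with $\beta=d+3$. If $d\ge2$, the same holds for almost all rates of range $r$ with $\beta=\frac d2+2$.
\end{theorem}

\begin{remark}
Some exceptional rates must be allowed in Theorem \ref{thm3}, since gradient models have $K=0$. We do not remove the $\ep$ from the upper bounds, and we do not identify the amplitude of the tail.
\end{remark}

\begin{remark}
Since $\beta>2$, estimate \eqref{semi} below shows that the corrector $\int_0^\infty P_tJ_p\dt$ has finite variance per unit volume in every dimension, including $d=1,2$. For random conductances, stationary square-integrable correctors are available in general only for $d>2$.
\end{remark}

\begin{example}
The rates $c_{b_i}=1+\alpha\,\eta_{-e_i}\eta_{2e_i}$ with $\alpha>-1$, $\alpha\ne0$, are even and not of gradient type. For them we obtain $K(t)\lesssim t^{-4+\ep}$ and $|D_R-D|\lesssim R^{-6+\ep}$ in $d=1$. In $d=3$ the bounds are $t^{-6+\ep}$ and $R^{-10+\ep}$.
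\end{example}

The upper bounds rest on an interior decay estimate for translation-invariant solutions of $\partial_tU=LU$, written as series in products of occupation variables. It is proved as follows:
\begin{itemize}
\item by Caccioppoli's inequality, the terms of degree larger than $k_0$ in a box are bounded by $C/k_0$ times the whole solution in the doubled box;
\item on large scales the term of degree $k\le k_0$ solves the heat equation for $k$ independent particles with diffusion matrix $D$;
\item translation invariance and symmetry force these limits, up to constants, to vanish to high order at the origin;
\item for large $k_0$ the terms of high degree are absorbed, and the resulting gain is iterated over scales.
\end{itemize}

\section{The main ingredients in the proofs}\label{sec:ing}

We first rewrite \eqref{gen} as a system. Let $\sigma_x=(\eta_x-\rho)/\sqrt\chi$. The products $\sigma_S=\prod_{x\in S}\sigma_x$ form an orthonormal basis of $L^2$. A \emph{series} is a complex function $U$ on the non-empty finite subsets of $\Z^d$. We think of it as $\sum_SU(S)\sigma_S$, with no convergence required. Its restriction to $\#S=k$ is its \emph{level} $k$. Series that depend only on $\#S$ are called \emph{trivial} and are denoted by $\kappa$.

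Let $S^b$ be the image of $S$ under the exchange of the two ends of $b$. Then $\nabla_bU(S)=U(S^b)-U(S)$, which vanishes unless $\#(S\cap b)=1$. Multiplication by $c_b$ and the generator become
\begin{equation}\label{sys}
(c_bU)(S)=\sum_{A\subset N_b}c_b(S\cap N_b,A)\,U\big((S\setminus N_b)\cup A\big),\qquad LU(S)=\sum_{b:\,\#(S\cap b)=1}(c_b\nabla_bU)(S),
\end{equation}
where $c_b(A,A')=\en{c_b\sigma_A\sigma_{A'}}$. These sums are finite, and $L\kappa=0$. Since $c_b$ does not act on $b$,
\begin{equation}\label{anti}
(c_b\nabla_bU)(S^b)=-(c_b\nabla_bU)(S).
\end{equation}
Writing $U\cdot V=\sum_SU(S)V(S)$, we obtain for finitely supported $V$
\begin{equation}\label{sbp}
V\cdot LU=-\frac12\sum_b\nabla_bV\cdot c_b\nabla_bU.
\end{equation}

From now on $c$ is any element of the compact set $\Omega$ of translation-covariant families of complex symmetric matrices $(c_b(A,A'))_{A,A'\subset N_b}$ that satisfy
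\begin{equation}\label{ell}
\Re(\bar v\cdot c_bv)\ge\lambda|v|^2,\qquad|c_bv|\le\lambda^{-1}|v|.
\end{equation}
In the even case we also require $c_{-b}(-A,-A')=c_b(A,A')$. The matrices coming from rates belong to $\Omega$ for every $\rho$. Constants in $\lesssim$ depend on $d,r,\lambda$, and on $\ep$ or the level $k$ where these occur. We write $L_0$ for the operator with $c\equiv1$, which is the generator of simple exclusion on each level.

We use the local quantities
\[
\|U\|_R^2:=\sum_{S\subset\Lambda_R}|U(S)|^2,\qquad\cE_R(U):=\sum_{b\subset\Lambda_R}\sum_{S\subset\Lambda_R}|\nabla_bU(S)|^2.
\]
The spectral gap of simple exclusion in a box of side $R$ is at least $R^{-2}/C$, whatever the number of particles (see, e.g., \cite{Q,CLR}). Hence, for $R\ge1$,
\begin{equation}\label{poin}
\inf_\kappa\|U-\kappa\|_R^2\lesssim R^2\cE_R(U).
\end{equation}

A series is \emph{invariant} if $U(S+z)=U(S)$, and \emph{odd} if $U(-S)=-U(S)$. For odd series the infimum in \eqref{poin} is attained at $\kappa=0$. We call $U$ \emph{admissible} if it is invariant and, in the even case, also odd. For invariant series let $(U,V):=\sum_{[S]}U(S)V(S)$, where the sum runs over translation classes. An invariant series is \emph{local} if it is supported on finitely many classes. Set
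\[
\cD(U,V):=\frac12\sum_{i=1}^d\nabla_{b_i}V\cdot c_{b_i}\nabla_{b_i}U,\qquad\cD_0(U):=\frac12\sum_{i=1}^d\sum_S|\nabla_{b_i}U(S)|^2.
\]
The bilinear form $\cD$ is symmetric, and it is bounded and coercive with respect to the energy $\cD_0$. As in \eqref{sbp}, $(V,LU)=-\cD(U,V)$ for local $V$. Counting translates in \eqref{poin} shows that for invariant $U$, with a suitable $\kappa=\kappa_R$ (zero if $U$ is odd),
\begin{equation}\label{poin2}
\cE_R(U)\lesssim R^d\cD_0(U),\qquad\sum_{[S]:\,\diam S\le R}|U(S)-\kappa(S)|^2\lesssim R^2\cD_0(U).
\end{equation}

A local function $f$ defines the local series $\Gamma_f(S)=\sum_z\en{f\sigma_{S+z}}$, and $(\Gamma_f,\Gamma_g)=\sum_z\mathrm{Cov}(f,\tau_zg)$. Let $\ell_p$ be the series on level one given by $\ell_p(\{x\})=p\cdot x$. For matrices that come from rates,
\begin{equation}\label{Jp}
J_p:=L\ell_p=\chi^{-1/2}\Gamma_j,\qquad p\cdot Dp=\inf_{V\text{ local}}\cD(\ell_p+V,\ell_p+V).
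\end{equation}

Finally, a \emph{solution of radius $R$} is a time-dependent series, $C^1$ in $t\in[-R^2,0]$, such that $\partial_tU(S)=LU(S)$ for all $S\subset\Lambda_R$. We measure it by
\[
\cN_R(U):=\int_{-R^2}^0\|U(t)\|_R^2\dt,\qquad\cX_R(U):=\inf_\kappa\cN_R(U-\kappa),
\]
where $\kappa$ does not depend on time.

\begin{lemma}\label{lm:cac}
There are constants $R_1,C_1$ such that every solution of radius $2R\ge2R_1$ satisfies
\begin{equation}\label{cac}
\int_{-R^2}^0\Big(R^2\cE_R(U)+\sum_{S\subset\Lambda_R}\#S\,|U(S)|^2\Big)\dt\le C_1\cN_{2R}(U).
\end{equation}
\end{lemma}

For $f=\sum_{S\subset\Lambda_R}U(S)\sigma_S$, the sum $\sum\#S\,|U(S)|^2$ is the right-hand side of the Efron--Stein inequality, and $\|U\|_R^2$ is the variance. Thus \eqref{cac} contains a reversed spectral gap inequality for solutions.

The next lemma is Varadhan's decomposition of closed forms \cite{V,FUY}, in the present notation.

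\begin{lemma}\label{lm:closed}
Let $G_b(S)\in\C$ satisfy $G_{b+z}(S+z)=G_b(S)$ and $\sum_i\sum_S|G_{b_i}(S)|^2<\infty$. Assume that $G$ sums to zero along every closed path of exchanges. Then $G=\nabla(\ell_q+W)$, where $q_i=G_{b_i}(\{0\})$ and $W$ is invariant with finite energy. Moreover, local series are dense, with respect to $\cD_0$, among invariant series of finite energy.
\end{lemma}

For $c\in\Omega$ and $q\in\C^d$, the Lax--Milgram lemma gives an invariant series $W_q$ of finite energy such that $\cD(\ell_q+W_q,V)=0$ for all local $V$. By Lemma \ref{lm:closed} it is unique up to a trivial series. Define
\begin{equation}\label{defD}
(Dq)_i:=\big(c_{b_i}\nabla_{b_i}(\ell_q+W_q)\big)(\{0\}).
\end{equation}
By \eqref{anti}, $\bar q\cdot Dq=\cD(\ell_q+W_q,\overline{\ell_q+W_q})$. Consequently $\Re(\bar q\cdot Dq)\ge\lambda|q|^2$ and $|D|\lesssim1$. For matrices that come from rates, this is the matrix in \eqref{var}.

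Write $Q^k_s=(-s^2,0)\times(-s,s)^{kd}$.

\begin{lemma}\label{lm:hom}
Let $R_n\to\infty$ and $c^n\to c$ in $\Omega$. Let $U_n$ be solutions of radius $R_n$ for the coefficients $c^n$, with $\cN_{R_n}(U_n)\le R_n^2$. Fix $k\ge1$. For $z_m=\lfloor R_nx_m\rfloor$, put
\[
u_n(t,x_1,\dots,x_k):=R_n^{kd/2}\,U_n(R_n^2t,\{z_1,\dots,z_k\})
\]
if the $z_m$ are distinct, and $u_n:=0$ otherwise. Then a subsequence converges in $L^2(Q^k_{1/4})$ to a solution of
\begin{equation}\label{heat}
\partial_tu=\sum_{m=1}^k\nabla_m\cdot D\nabla_mu.
\end{equation}
\end{lemma}

These lemmas lead to the central estimate. Put $\gamma:=2\beta+d$, so that $\gamma=3d+6$ in the even case and $\gamma=2d+4$ in the general case.

\begin{prop}\label{prop}
For every $\ep>0$, every admissible solution of radius $R$ satisfies
\begin{equation}\label{decay}
\cX_s(U)\lesssim\Big(\frac sR\Big)^{\gamma+2-\ep}\cX_R(U),\qquad1\le s\le R.
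\end{equation}
In particular, if $Z$ is admissible and $LZ(S)=0$ for all $S\subset\Lambda_R$, then
\begin{equation}\label{decay2}
\inf_\kappa\|Z-\kappa\|_s^2\lesssim\Big(\frac sR\Big)^{\gamma-\ep}\inf_\kappa\|Z-\kappa\|_R^2.
\end{equation}
\end{prop}

\section{Proofs of the main ingredients}\label{sec:pf}

\begin{proof}[Proof of Lemma \ref{lm:cac}]
\mbox{}

\step{1} The cut-off. Let $\zeta:\R\to[0,1]$ be Lipschitz, equal to $1$ below $\frac54$ and to $0$ above $\frac32$. Set
\[
Y(S):=\sum_{x\in S}e^{|x|},\qquad\psi(S):=\zeta\big(R^{-1}\log Y(S)\big).
\]
If $R_1$ is large, then $\psi(S)=1$ for $S\subset\Lambda_R$, and $\psi(S)=0$ unless $S\subset\Lambda_{3R/2}$.

For each bond $b$, divide the sets with $\#(S\cap b)=1$ into \emph{blocks} $B$, according to $S\setminus(N_b\cup b)$. Both $\nabla_b$ and $c_b$ act separately on each block. Let $\psi_B$ and $\omega_B$ be the maximum and the oscillation of $\psi$ on $B$. We claim that for every $S$,
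\begin{equation}\label{osc}
\sum_{(b,B):\,S\in B}\omega_B^2\lesssim R^{-2}\,\mathbf 1_{S\subset\Lambda_{2R}}.
\end{equation}
Indeed, let $S,S'\in B$ and $S\cap b=\{x\}$. The two sets agree outside $N_b\cup b$, and each has a point inside it. The points inside contribute an amount comparable to $e^{|x|}$ to both $Y(S)$ and $Y(S')$. Hence $\omega_B\lesssim R^{-1}e^{|x|}/Y(S)$. Each $x\in S$ lies on $2d$ bonds, and $\sum_{x\in S}(e^{|x|}/Y(S))^2\le1$. Finally, if $\psi_B>0$, then all sets in $B$ lie in $\Lambda_{3R/2+r+1}\subset\Lambda_{2R}$. This proves \eqref{osc}.

\step{2} Energy estimate. Let $|\cdot|_B$ be the $\ell^2$-norm on a block, and let $\cdot_B$ be the corresponding bilinear product. On $B$ we have $|\psi^2-\psi_B^2|\le2\psi_B\omega_B$. Therefore, by \eqref{ell},
\begin{align*}
\Re\big(\nabla_b(\psi^2\bar U)\cdot_Bc_b\nabla_bU\big)&\ge\lambda\psi_B^2|\nabla_bU|_B^2-4\lambda^{-1}\psi_B\omega_B|U|_B|\nabla_bU|_B\\
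&\ge\frac\lambda2\psi_B^2|\nabla_bU|_B^2-C\omega_B^2|U|_B^2.
\end{align*}
Also $|\nabla_b(\psi U)|_B\le\psi_B|\nabla_bU|_B+2\omega_B|U|_B$. We test the equation with $\psi^2\bar U$ and use \eqref{sbp} and \eqref{osc} to get
\[
\frac{\mathrm d}{\mathrm dt}\sum_S\psi^2|U|^2+\frac\lambda4\sum_b\sum_S|\nabla_b(\psi U)|^2\lesssim R^{-2}\|U\|_{2R}^2.
\]
Multiply by a function of time that rises linearly from $0$ at $-4R^2$ to $1$ at $-R^2$ and then stays constant. Integration gives
\begin{equation}\label{cac2}
\int_{-R^2}^0\sum_b\sum_S|\nabla_b(\psi U)|^2\dt\lesssim R^{-2}\cN_{2R}(U).
\end{equation}
This bounds the first term in \eqref{cac}.

\step{3} High levels. By \eqref{cac2}, it remains to show that for $W$ supported on subsets of $\Lambda_{3R/2}$,
\begin{equation}\label{gs}
\sum_S\#S\,|W(S)|^2\lesssim R^2\sum_b\sum_S|\nabla_bW(S)|^2.
\end{equation}
The function $g(x)=\prod_i\cos\frac{\pi x_i}{8R}$ is positive on $\Lambda_{2R}$ and satisfies $-\Delta g=\mu g$ with $\mu\gtrsim R^{-2}$. Let $h(S)=\prod_{x\in S}g(x)$. As in Liggett's comparison between exclusion and independent walks \cite{Li}, we find for $S\subset\Lambda_{3R/2}$
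\[
-\frac{L_0h(S)}{h(S)}=\mu\,\#S+\sum_{\text{bonds }\{x,y\}\subset S}\Big(\frac{g(x)}{g(y)}+\frac{g(y)}{g(x)}-2\Big)\ge\mu\,\#S.
\]
Now sum the elementary inequality $|\nabla_bW|^2\ge\nabla_bh\,\nabla_b(|W|^2/h)$ over $b$ and $S$, and use \eqref{sbp}. This yields \eqref{gs}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:hom}]
We write $R=R_n$. By Lemma \ref{lm:cac},
\begin{equation}\label{enb}
\int_{-1/4}^0R^2\,\cE_{R/2}\big(U_n(R^2t)\big)\dt\lesssim1.
\end{equation}

\step{1} Compactness. For each $z\in(\Z^d)^k$ choose a $k$-point set $S(z)$ whose points can be paired with $z_1,\dots,z_k$ at bounded distance. We take $S(z)=\{z_1,\dots,z_k\}$ if these points are distinct. Define $\tilde u_n$ like $u_n$, but using $S(z)$.

If $z,z'$ are neighbours, then $S(z)$ and $S(z')$ are joined by a bounded number of exchanges close to their points. Each set and each exchange is used in this way a bounded number of times. By \eqref{enb}, the functions $\tilde u_n$ and their difference quotients with step $1/R$ are therefore bounded in $L^2(Q^k_{1/3})$. Moreover, $u_n=\tilde u_n$ outside a set of spatial measure $O(1/R)$.

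Let $\varphi\in C_c^\infty((-\frac13,\frac13)^{kd})$ be symmetric in $x_1,\dots,x_k$, and let $\Phi(S)=R^{-kd/2}\varphi(S/R)$ on level $k$. Then $\sum_b\sum_S|\nabla_b\Phi|^2=O(R^{-2})$. By \eqref{sbp} and \eqref{enb}, the function $t\mapsto\Phi\cdot U_n(R^2t)$ is bounded in $H^1(-\frac19,0)$. Up to an error that tends to zero in $L^2(\mathrm dt)$, it equals $\frac1{k!}\int\varphi\,\tilde u_n$. So these integrals are precompact in $L^2(\mathrm dt)$. Since $u_n$ is symmetric, the same is true for $\varphi$ that are not symmetric.

By Rellich's theorem, finitely many such integrals determine $\tilde u_n(t)$ in $L^2$, up to an arbitrarily small multiple of its discrete $H^1$-norm. Hence, along a subsequence, $\tilde u_n$ and $u_n$ converge in $L^2(Q^k_{1/4})$ to a symmetric function $u$ with $\nabla u\in L^2$.

\step{2} Two-scale limit of the gradient. Let $O\subset Q^k_{1/4}$ be the set where $x_1,\dots,x_k$ are distinct. For a bond $b$ and a non-empty finite set $A$, put
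\[
S_A(z):=(A+z_1)\cup\{z_2,\dots,z_k\},\qquad G^n_b(A;t,x):=R^{kd/2+1}\,(\nabla_{b+z_1}U_n)\big(R^2t,S_A(z)\big).
\]
Consider a compact subset of $O$, finitely many sets $A$, and large $n$. Then the pair $(b_i+z_1,S_A(z))$ determines $A$ and $z$, up to a permutation of $z_2,\dots,z_k$. By \eqref{enb} and a diagonal argument, we may thus assume that $G^n_b(A)\rightharpoonup G_b(A)$ in $L^2_{\rm loc}(O)$ for all $b,A$, and
\[
\int_O\sum_i\sum_A|G_{b_i}(A)|^2<\infty.
\]
Translating $b$ and $A$ together shifts $x_1$ by $O(1/R)$, so $G_{b+y}(A+y)=G_b(A)$. The sum of $G^n$ along a closed path of exchanges vanishes, and this passes to the limit. Also $G_{b_i}(\{0\})=\partial_{x_{1,i}}u$. Lemma \ref{lm:closed} now shows that for almost every $(t,x)$,
\begin{equation}\label{Gform}
G=\nabla(\ell_q+W),\qquad q=\nabla_1u(t,x),
\end{equation}
where $W$ is invariant with finite energy. The matrix $c^n_{b+z_1}$ acts only on sites near $z_1$. Therefore
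\begin{equation}\label{flux}
R^{kd/2+1}\,(c^n_{b+z_1}\nabla_{b+z_1}U_n)\big(R^2t,S_A(z)\big)\rightharpoonup(c_bG_b)(A)\qquad\text{in }L^2_{\rm loc}(O).
\end{equation}

\step{3} The cell problem. Write the equation for $U_n$ at the set $S_A(z)$ and multiply it by $R^{kd/2+1}$. We pass to the limit in the sense of distributions on $O$.

The left-hand side is $R^{-1}\partial_t\big[R^{kd/2}U_n(R^2t,S_A(z))\big]$. The bracket is bounded in $L^2_{\rm loc}(O)$, so this term tends to zero.

On the right-hand side, consider first the two bonds in direction $e_i$ at a point $z_m$ with $m\ge2$. By \eqref{anti} they contribute $F_n(x)-F_n(x')$. Here $F_n$ is the rescaled flux through $\{z_m,z_m+e_i\}$, and $x'$ is obtained from $x$ by shifting $x_m$ by $-e_i/R$. Since $F_n$ is bounded in $L^2_{\rm loc}(O)$ by \eqref{enb}, this difference tends to zero as well.

The remaining bonds are covered by \eqref{flux}. We conclude that almost everywhere
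\[
\sum_b(c_bG_b)(A)=0\qquad\text{for all }A.
\]
In view of \eqref{Gform}, this says that $\cD(\ell_q+W,V)=0$ for all local $V$. Hence $\nabla W=\nabla W_q$, and \eqref{defD} gives
\begin{equation}\label{const}
(c_{b_i}G_{b_i})(\{0\})=(D\nabla_1u)_i.
\end{equation}

\step{4} Conclusion. Take a symmetric $\varphi\in C_c^\infty(Q^k_{1/4})$, which need not vanish where two points coincide. Define $\Phi$ as in Step 1, now depending on time, and test the equation with it. By \eqref{sbp} and \eqref{anti},
\[
\int\partial_t\Phi\cdot U_n\dt=\int\sum_{\#S=k}\ \sum_{y\in S}\ \sum_{i=1}^d\nabla_{b_i+y}\Phi(S)\,\big(c^n_{b_i+y}\nabla_{b_i+y}U_n\big)(S)\dt.
\]
By \eqref{enb} and the Cauchy--Schwarz inequality, the sets that have two points within distance $\delta R$ contribute $O(\delta^{d/2})+o(1)$. To the other sets we apply \eqref{flux} and \eqref{const}. Letting $n\to\infty$ and then $\delta\to0$, we obtain
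\[
\iint u\,\partial_t\varphi=k\iint\nabla_1\varphi\cdot D\nabla_1u=\sum_{m=1}^k\iint\nabla_m\varphi\cdot D\nabla_mu.
\]
Since $u$ is symmetric, this is \eqref{heat}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop}]
Fix $k_0$ such that $C_1/k_0\le2^{-(\gamma+3)}$. In Steps 1 and 2 we consider any sequence of admissible solutions $U_n$ of radii $R_n\to\infty$, with coefficients in $\Omega$ and $\cX_{R_n}(U_n)=R_n^2$. After subtracting a trivial series, which is zero in the even case, we have $\cN_{R_n}(U_n)=R_n^2$.

\step{1} The low levels. Along a subsequence the coefficients converge, and Lemma \ref{lm:hom} gives limits $u^1,\dots,u^{k_0}$ of the first $k_0$ levels. By interior regularity for \eqref{heat}, each $u^k$ and its derivatives up to order three are bounded on the closure of $Q^k_{1/8}$, by a constant that does not depend on the sequence. We claim that
\begin{equation}\label{low}
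\sum_{k\le k_0}\int_{Q_s^k}|u^k-u^k(0,0)|^2\lesssim s^{\gamma+2},\qquad s\le\tfrac18.
\end{equation}
Invariance gives $\sum_m\nabla_mu^k=0$. By symmetry the vectors $\nabla_mu^k(t,0)$ are all equal, so they vanish. Hence $|u^k-u^k(0,0)|\lesssim s^2$ on $Q^k_s$. Moreover, $u^1$ is constant by invariance and \eqref{heat}. Since $|Q^k_s|\lesssim s^{kd+2}$, the left-hand side of \eqref{low} is $O(s^{2d+6})$. This is the claim in the general case.

In the even case $u^k$ is odd in $x$. Then $u^k(t,0)$ and $\nabla^2u^k(t,0)$ vanish too, and $|u^k|\lesssim s^3$ on $Q_s^k$. Furthermore, if $\#S\le2$, then $-S$ is a translate of $S$. An odd invariant series therefore vanishes on levels one and two. The left-hand side of \eqref{low} is thus $O(s^{3d+8})$, as claimed.

\step{2} Absorption of the high levels. Let $\tilde U_n$ be obtained from $U_n$ by subtracting the constant $R_n^{-kd/2}u^k(0,0)$ on each level $k\le k_0$. It is again a solution. Set
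\[
a(s):=\limsup_{n\to\infty}R_n^{-2}\,\cN_{sR_n}(\tilde U_n),
\]
and note that $a(\frac18)\lesssim1$. We estimate the levels $k\le k_0$ by \eqref{low} and strong convergence, and the levels $k>k_0$ by the second term in \eqref{cac}. This gives
\[
a(s)\le Cs^{\gamma+2}+\frac{C_1}{k_0}\,a(2s)\le Cs^{\gamma+2}+2^{-(\gamma+3)}a(2s),\qquad s\le\tfrac1{16}.
\]
By induction $a(s)\le C_*s^{\gamma+2}$ for all dyadic $s\le\frac18$, where $C_*$ depends only on $d,r,\lambda$.

\step{3} Iteration. Choose a dyadic $\theta\le\frac18$ with $C_*\theta^\ep<1$. There exists $R_0$ such that
\[
\cX_{\theta R}(U)\le\theta^{\gamma+2-\ep}\cX_R(U)
\]
for all $c\in\Omega$ and all admissible solutions of radius $R\ge R_0$. Otherwise a normalized sequence of counterexamples would contradict Step 2. We iterate this inequality down to the scale $\max(s,R_0)$ and use that $\cX_s$ is increasing in $s$. This proves \eqref{decay}. Applying it to a time-independent solution gives \eqref{decay2}.
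\end{proof}

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}\label{sec:up}

We continue to allow any $c\in\Omega$, because this is needed for Theorem \ref{thm3}. A \emph{source} is a local admissible series $J$ such that $(J,\kappa)=0$ for all trivial $\kappa$. Constants may now also depend on a bound $m\ge1$ for $(J,\bar J)$ and for the diameters of the sets in the support of $J$. For invariant $Z$ we then have
\begin{equation}\label{src}
|(J,Z)|\lesssim\inf_\kappa\|Z-\kappa\|_m.
\end{equation}
Since $(J_p,Z)=-\cD(\ell_p,Z)$, the series $J_p$ is a source, with $m=m(d,r,\lambda)$.

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $\cH$ be the Hilbert space of admissible series with $\|U\|_\cH^2:=(U,\bar U)<\infty$. The form $\cD(U,\bar V)$, defined on the elements of finite energy, is closed and sectorial. Local series are a core, as one sees by truncating first the level and then the diameter. The form generates a contraction semigroup $P_t$ with $(P_tU,V)=(U,P_tV)$, and $P_tU$ solves $\partial_tP_tU=LP_tU$ for $t>0$.

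\step{1} We claim that for every source $J$,
\begin{equation}\label{semi}
\|P_TJ\|_\cH^2\lesssim(1+T)^{-\beta+\ep}.
\end{equation}
We may assume that $T$ is large. Let $g\in\cH$, $R^2=T/2$ and $U(t)=P_{T+t}g$. Each translation class has $O(R^d)$ representatives in $\Lambda_R$, so $\cX_R(U)\lesssim R^{d+2}\|g\|_\cH^2$.

The series $LJ$ is also a source, and $\frac{\mathrm d}{\mathrm dt}(J,U)=(LJ,U)$. We use Sobolev's inequality on $(-1,0)$, then \eqref{src} for $J$ and $LJ$, and finally \eqref{decay}. For some $m'\lesssim1$ this gives
\[
|(P_TJ,g)|^2=|(J,U(0))|^2\lesssim\cX_{m'}(U)\lesssim R^{-(\gamma+2)+\ep}R^{d+2}\|g\|_\cH^2=R^{-2\beta+\ep}\|g\|_\cH^2.
\]
As $g$ is arbitrary, \eqref{semi} follows.

\step{2} Now let $c$ come from rates, and put $f_t(\eta)=\mathbb E_\eta[j(\eta(t))]$. By the standard propagation bounds for finite-range particle systems \cite[Chapter I]{Li}, the dependence of $f_t$ and $Lf_t$ on the site $x$ decays exponentially in $|x|$, locally uniformly in $t$. Hence $t\mapsto\Gamma_{f_t}$ is a $C^1$ curve in $\cH$ of finite energy, and it solves $\partial_tU=LU$. Because local series are a core, $\Gamma_{f_t}=P_t\Gamma_j$. By \eqref{Jp},
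\[
K(t)=\chi\,(J_p,P_tJ_p)=\chi\,\|P_{t/2}J_p\|_\cH^2,
\]
and \eqref{semi} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
It suffices to consider large $R$ and $M$. Combining \eqref{src}, \eqref{decay2} and \eqref{poin}, we see that for admissible $Z$,
\begin{equation}\label{key}
|(J,Z)|^2\lesssim R^{-2(\beta-1)+\ep}\,R^{-d}\cE_R(Z)\qquad\text{if }LZ(S)=0\text{ for all }S\subset\Lambda_R.
\end{equation}

\step{1} Local approximation. Let $\cV$ be the Hilbert space of admissible series of finite energy, modulo trivial ones. Let $\cV_R$ be the subspace of those represented by series supported on $\{\diam S\le2R\}$. Given a source $J$, let $V\in\cV$ and $V_R\in\cV_R$ solve $\cD(\cdot,Z)=(J,Z)$ for all $Z$ in the respective space. We claim that
\begin{equation}\label{gal}
e_R(c,J):=(J,V-V_R)\qquad\text{satisfies}\qquad|e_R(c,J)|\lesssim R^{-2(\beta-1)+\ep}.
\end{equation}
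The error $E=V-V_R$ is $\cD$-orthogonal to $\cV_R$, so $e_R=\cD(E,E)$. By the Lax--Milgram lemma we can write $\bar E=Z_R+Z$, where $Z_R\in\cV_R$, the series $Z$ is $\cD$-orthogonal to $\cV_R$, and $\cD_0(Z)\lesssim\cD_0(E)$. The orthogonality implies that $LZ(S)=0$ whenever $\diam S\le2R$. By \eqref{key} and \eqref{poin2},
\[
\cD_0(E)\lesssim|\cD(E,\bar E)|=|\cD(E,Z)|=|\cD(V,Z)|=|(J,Z)|\lesssim R^{-(\beta-1)+\ep/2}\,\cD_0(E)^{1/2}.
\]
This proves \eqref{gal}.

For rates, \eqref{Jp} and Lemma \ref{lm:closed} give $p\cdot(D_R-D)p=e_R(c,J_p)\ge0$. In the even case nothing is lost by minimizing over odd series only, since $\ell_p$ is odd and $\cD$ is invariant under reflection. This is the first assertion.

\step{2} Periodic approximation. Let $R=\lfloor M/10\rfloor$, and let $F$ be a minimizer on $\mathbb T_M$, divided by $\sqrt\chi$. By averaging, we may take $F$ invariant, and odd in the even case. Let $\cD^\per$ be the Dirichlet form on the torus divided by $M^d$.

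Every element of $\cV_R$ can be periodized without changing the value of the functional, because all the sites involved in the term of a given bond fit into one period. Hence, for $J=J_p$, the periodization $F_R$ of $V_R$ is the Galerkin projection of $F$. With $E=F-F_R$, we get as before
\[
p\cdot(D_R-D_M^\per)p=\cD^\per(E,E)=(J_p,Z).
\]
Here $Z$ is the admissible series on $\Z^d$ that agrees with the coefficients of $E$ on sets of diameter less than $M/2$ and vanishes on all other sets. Galerkin orthogonality gives $LZ(S)=0$ for $S\subset\Lambda_R$, and $\cE_R(Z)\lesssim M^d\cD^\per(E,E)$. By \eqref{key}, $\cD^\per(E,E)\lesssim M^{-2(\beta-1)+\ep}$. Together with Step 1 this proves the second assertion.
\end{proof}

\section{Proof of Theorem \ref{thm3}}\label{sec:low}

The inequalities ``$\le$'' follow from Theorems \ref{thm1} and \ref{thm2}. For the converse we prove lower bounds for simple exclusion, and transfer them by analyticity in the rates. We may assume that $p_1\ne0$.

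\step{1} A harmonic series. We construct a real admissible series $H$, supported on a single level, such that
\begin{equation}\label{H}
L_0H=0,\qquad\|H\|_R^2\lesssim R^\gamma,\qquad\nabla_{b_1}H\not\equiv0.
\end{equation}
In the general case with $d\ge2$, take $H(\{x,y\})=(x_1-y_1)(x_2-y_2)$. This polynomial is harmonic for independent walks, and it vanishes when $x$ and $y$ are equal or adjacent. Hence $L_0H=0$, and the other two properties are clear.

In the even case we start on level three from
\[
\Pi(S):=\sum_{x\in S}(x_1-\bar x_1)^3,
\]
where $\bar x$ is the barycentre of $S$. This series is odd and invariant, and $\|\Pi\|_R^2$ is comparable to $R^{3d+6}$ for large $R$. As a polynomial in three points, $\Pi$ is harmonic for independent walks. So $g:=L_0\Pi$ vanishes unless $S$ contains an adjacent pair $x,y$. The two suppressed jumps of such a pair contribute
\[
2\Pi(x,y,z)-\Pi(x,x,z)-\Pi(y,y,z),
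\]
which is a second difference of a cubic polynomial. Thus $|g(S)|\lesssim\diam S$.

Let $g_n$ be the restriction of $g$ to $2^n\le\diam S<2^{n+1}$, for $n\ge0$. It is supported on $O(2^{nd})$ classes, so $\|g_n\|_\cH^2\lesssim2^{n(d+2)}$. By \eqref{poin2} and the Lax--Milgram lemma, there is an odd invariant $w_n$ on level three with
\[
-L_0w_n=g_n,\qquad\cD_0(w_n)\lesssim2^{n(d+4)}.
\]
By \eqref{poin} and \eqref{poin2}, $\|w_n\|_R^2\lesssim R^{d+2}2^{n(d+4)}$ for all $R\ge1$. For $R\le2^{n-2}$ we improve this by \eqref{decay2} with $\ep=\frac12$:
\[
\|w_n\|_R^2\lesssim(2^{-n}R)^{3d+6-\frac12}\,2^{n(2d+6)}=R^{2d+6}\,(2^{-n}R)^{d-\frac12}.
\]
Therefore $w=\sum_nw_n$ converges, and $\|w\|_R^2\lesssim R^{2d+6}$. The series $H=\Pi+w$ has the first two properties in \eqref{H}.

Suppose that $\nabla_{b_1}H\equiv0$. Then $H(S)$ depends only on the number of points of $S$ on each line parallel to $e_1$. So $H$ is unchanged by the reflection $x_1\mapsto-x_1$, while $\Pi$ changes sign. This forces $\|\Pi\|_R\le\|w\|_R$, which is false for large $R$.

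\step{2} Choice of a perturbation. Let $\mathcal A$ be the real vector space spanned by the rates of range $r$ (by the even ones, in the even case). For $a\in\mathcal A$ let $L_a$ be the operator \eqref{sys} with coefficients $a$. Then $J^a:=L_a\ell_p$ is a source. We claim that the linear form $a\mapsto(J^a,H)$ is not zero if $r\ge r_*(d)$.

By \eqref{H} there is a set $A$, disjoint from $b_1$, with $\nabla_{b_1}H(A\cup\{0\})\ne0$. Take $a_{b_i}=0$ for $i\ne1$. In the general case $a_{b_1}=\sigma_A$ gives
\[
(J^a,H)=-p_1\nabla_{b_1}H(A\cup\{0\})\ne0.
\]
In the even case take $a_{b_1}=\sigma_A+\sigma_{e_1-A}$. Since $H$ is odd and invariant, this gives twice the same value. The claim follows once $r$ is so large that $A\subset N_{b_1}$.

\step{3} Lower bounds for simple exclusion. Fix $a$ with $(J^a,H)\ne0$ and write $J=J^a$. Let $P^0_t$ be the semigroup for $c\equiv1$. We claim that for every $\ep>0$ and large $t,R$, with constants that may depend on $a$,
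\begin{equation}\label{lb}
(J,P^0_tJ)\gtrsim t^{-\beta-\ep},\qquad e_R(1,J)\gtrsim R^{-2(\beta-1)}.
\end{equation}
The semigroup $P_t^0$ preserves levels, and on the level of $H$ it describes two or three exclusion particles. In the stirring construction each of these particles performs a simple random walk. As $H$ is harmonic and grows polynomially, $(P^0_tJ,H)=(J,H)$. For any $\delta>0$, the sets of diameter larger than $t^{1/2+\delta}$ contribute $o(1)$ to the left-hand side. By \eqref{H}, the sum of $H^2$ over the remaining classes is $O(t^{(1/2+\delta)(\gamma-d)})$. Since $\gamma-d=2\beta$ and $(J,P^0_{2t}J)=\|P_t^0J\|_\cH^2$, the Cauchy--Schwarz inequality gives the first bound.

For the second bound, let $Z$ be $H$ multiplied by a cut-off in $\diam S$ that decreases linearly from $1$ at $3R$ to $0$ at $4R$. By \eqref{H} and Lemma \ref{lm:cac},
\[
\cD_0(Z)\lesssim R^{-d}\big(\cE_{5R}(H)+R^{-2}\|H\|_{5R}^2\big)\lesssim R^{\gamma-d-2}=R^{2(\beta-1)}.
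\]
Since $L_0Z(S)=0$ for $\diam S\le2R$, we have $\cD(V_R,Z)=0$, where $\cD$ and $V_R$ now refer to $c\equiv1$. Hence
\[
|(J,H)|^2=|(J,Z)|^2=|\cD(V-V_R,Z)|^2\le e_R(1,J)\,\cD_0(Z),
\]
and \eqref{lb} is proved.

\step{4} Analytic continuation. Consider the rates $1+\delta a$, for $\delta$ in the convex open set
\[
\Sigma:=\{\delta\in\C:\ \Re(1+\delta a_{b_i}(\eta))>0\text{ for all }i,\eta\}.
\]
Their matrices satisfy \eqref{ell}, with $\lambda$ uniform on compact subsets of $\Sigma$. Let $P^\delta_t$ be the associated semigroup, and put $F_t(\delta):=(J,P^\delta_tJ)$. The forms $\cD$ have a common domain and depend affinely on $\delta$, so $F_t$ is holomorphic in $\Sigma$ (see \cite[Chapters VII and IX]{Ka}). By \eqref{semi}, for every $\ep>0$ and $t\ge1$,
\begin{equation}\label{ub}
|F_t(\delta)|\le C_\ep t^{-\beta+\ep}\qquad\text{locally uniformly in }\Sigma.
\end{equation}
Because $L_0\ell_p=0$, the source $J_p$ of the rates $1+\delta a$ equals $\delta J$. For real $\delta$ we thus have $K(t)=\chi\delta^2F_t(\delta)$.

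Suppose that $\limsup\log K(t)/\log t<-\beta$ for a set of real $\delta$ of positive measure. Then there are $\ep_0>0$ and a compact set $E\subset\Sigma\cap\R\setminus\{0\}$ of positive measure such that $|F_t|\le t^{-\beta-\ep_0}$ on $E$ for all $t\ge1/\ep_0$. Choose an open rectangle $\Sigma'\Subset\Sigma$ containing $E$ and $0$. The harmonic measure $\omega$ of $E$ in $\Sigma'\setminus E$, seen from $0$, is positive. The two-constants theorem \cite[Section 4.3]{Ra} and \eqref{ub} give
\[
|F_t(0)|\le\big(t^{-\beta-\ep_0}\big)^\omega\big(C_\ep t^{-\beta+\ep}\big)^{1-\omega}.
\]
For small $\ep$ this contradicts \eqref{lb}.

The function $\delta\mapsto e_R(1+\delta a,J)$ is holomorphic by the Lax--Milgram lemma, and for real $\delta$ its product with $\delta^2$ is $p\cdot(D_R-D)p$. The same argument applies to it, with \eqref{gal} in place of \eqref{ub}.

We have shown that both identities of Theorem \ref{thm3} hold for almost all rates on the line $1+\R a$, provided $(J^a,H)\ne0$. By Step 2 this condition holds for almost every direction $a$. Integrating in polar coordinates around $c\equiv1$ finishes the proof.\qed

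\section{Proof of the decomposition of closed forms}\label{sec:closed}

Lemma \ref{lm:closed} is known \cite{V,FUY}. It has a short proof in terms of series, which we include to keep the paper self-contained.

\begin{proof}[Proof of Lemma \ref{lm:closed}]
\mbox{}

\step{1} Any two sets of the same cardinality are joined by exchanges. Since $G$ sums to zero along closed paths, $G=\nabla W'$ for some series $W'$. By covariance, $S\mapsto W'(S+e_i)-W'(S)$ has zero gradient, so on level $k$ it equals a constant $q^k_i$. On level one this says that $W'=\ell_q+\text{const}$.

Let $k\ge2$, and take a set $S$ whose points are far apart. We pass from $S$ to $S+e_i$ by moving one point at a time. Each of the $k$ increments is a value of $G_{b_i}$ at a set of large diameter, and these values tend to zero by square summability. Hence $q^k=0$, and $W:=W'-\ell_q$ is invariant with finite energy.

\step{2} For the density statement, note that $\cD_0$ is a sum over levels and vanishes on invariant series of level one. So we may assume that $W$ is supported on one level $k\ge2$. Let $\zeta_R$ be a cut-off in $\diam S$ that decreases linearly from $1$ at $R$ to $0$ at $2R$. Let $\kappa$ be the constant on level $k$ provided by \eqref{poin2} at radius $2R+1$. The series $W_R=\zeta_R(W-\kappa)$ is local, and
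\[
\cD_0(W_R)\lesssim\cD_0(W)+R^{-2}\sum_{[S]:\,\diam S\le2R+1}|W(S)-\kappa(S)|^2\lesssim\cD_0(W).
\]
Moreover, $\nabla_{b_i}W_R\to\nabla_{b_i}W$ pointwise, and hence weakly in $\ell^2$. A linear subspace has the same weak and strong closure, which proves the claim.
\end{proof}

\end{document}
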